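\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Scaling Exponents of Gaussian Random Surfaces\\[4pt] beyond the $c=1$ Barrier}

\vspace{24pt}
\underline{ABSTRACT}
\end{center}

Chaudhuri and Minic found formally real scaling exponents for random surfaces in more than two dimensions by coupling internal bosons to the world-sheet curvature. For real couplings their exponents are real only when the effective central charge satisfies $c\ge25$. We regulate the theory as a sum over planar maps with positive weights $(\det\Delta)^{-c/2}$, and prove that on the sphere the string susceptibility is $1/2$ and the Hausdorff dimension is $4$. The proof covers every $c\ge2$ in a weakly coupled quartic model, and hence every integer dimension above the barrier. For the sum over all planar maps, which has no adjustable coupling, it covers every $c\ge8$. No interaction favoring branching is added, but the surfaces turn out to be branched polymers.

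\vspace{24pt}
\noindent{\bf 1. Introduction}
\vspace{12pt}

The planar expansion, strong coupling lattice gauge theory and the solution of two-dimensional Yang-Mills theory all suggest that gauge fields can be traded for random surfaces \cite{gauge}. Such a description requires surfaces in three or four dimensions. For the Polyakov string \cite{pol} with matter of central charge $c$, however, the susceptibility exponent on the sphere is predicted to be \cite{kpz}
\begin{equation}\label{kpz}
\gamma_{str}=\tfrac1{12}\Big(c-1-\sqrt{(1-c)(25-c)}\Big),
\end{equation}
which is complex for $1<c<25$. Chaudhuri and Minic \cite{cm} added internal bosons coupled linearly to the curvature, and obtained real exponents in physical dimensions. They emphasized that the calculation is formal, because the ground state is unstable.

Other work on $c>1$ is of four kinds. (i) Further modifications of the Liouville action give real exponents by formal conformal field theory arguments \cite{formal}. (ii) The Gaussian model on random lattices \cite{dt} is expected to degenerate into branched polymers, with $\gamma_{str}=1/2$. The evidence includes a conditional theorem for hypercubic surfaces \cite{dfj}, the limit of infinite dimension \cite{adfo}, a renormalization group scenario \cite{david}, and a mean field expansion \cite{am}. (iii) Branched polymers have been derived in models where branching is given its own weight \cite{das,fs}, or where the Gaussian matter is replaced by a solvable loop or cluster model \cite{loop}. (iv) Liouville gravity with $1<c<25$ has been constructed probabilistically \cite{ghpr}. The closest rigorous result is that of Bhatia, Gwynne and Sung \cite{bgs}, who proved a branched polymer limit for maps designed to reproduce the loop structure of that construction. Their maps are not weighted by the Gaussian matter integral. For that weight, whose scaling limit is an open problem \cite{park}, we know of no proof of the value of $\gamma_{str}$ at any finite $c>1$.

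In this paper we give such a proof. It applies to the model of \cite{cm} for every target dimension, every number of internal bosons and every real value of the curvature couplings. In Section 2 we define the regulated theory, state the result and establish the convergence estimates on which it rests. The exponents are derived in Section 3, and the limitations are discussed in Section 4.

\vspace{24pt}
\noindent{\bf 2. The World-sheet Theory}
\vspace{12pt}

The action of \cite{cm}, for $C\ge1$ coordinates $\vec X$ and $N\ge1$ internal bosons, is
\begin{equation}
S=\frac1{4\pi}\int d^2\sigma\sqrt g\,\Big[\tfrac12(\partial\vec X)^2+\sum_i\big(\tfrac12(\partial\phi_i)^2+B_iR\phi_i\big)\Big].
\end{equation}
Put $g_{ab}=e^\eta\hat g_{ab}$ and $\phi_i=\psi_i-B_i\eta$. Then $S$ becomes the same action for $\vec X$ and $\psi_i$ in the metric $\hat g$, minus $\sum_iB_i^2S_L/4\pi$, where $S_L=\int\sqrt{\hat g}\,(\frac12(\partial\eta)^2+\hat R\eta)$. Including the anomaly of the measure, the matter integral is proportional to $\exp(cS_L/48\pi)$, with
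\begin{equation}\label{c}
c=C+N+12\sum_iB_i^2 .
\end{equation}
(Fixing the constant mode of $\phi_i$ at a point inserts an operator of dimension zero, and leaves this unchanged.) By Polyakov's formula, the matter integral on the sphere is therefore the power $-c/2$ of the Laplacian determinant. This is the standard background charge shift.

Both solutions in \cite{cm} contain the square root in (\ref{kpz}). For $N=1$ their radicand is $(24-C-12B^2)(-12B^2-C)$. For $N>1$ they impose $6NB^2=25-C-N$, so that $c=50-C-N$, and their radicand is $(C+N-25)(C+N-49)$. Each equals $(1-c)(25-c)$. Real couplings give $c\ge2$, and the exponents of \cite{cm} are then real only for $c\ge25$.

This continuum argument serves only to motivate the following definition. Let $M$ be a planar map, with loops and multiple edges allowed. Its area is its number $n$ of edges. Its Laplacian determinant, with one vertex removed, is its number $\tau(M)$ of spanning trees. Set
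\begin{equation}\label{Z}
Z_n=\sum_{|M|=n}\frac{w(M)}{|{\rm Aut}\,M|},\qquad w(M)=\tau(M)^{-s}\prod_{v}w_{\deg v},\qquad s=\frac c2 .
\end{equation}
Given $M$, the vertex positions $X_v\in\mathbb R^C$ have the Gaussian action $\frac12\sum_{\langle uv\rangle}(X_u-X_v)^2$. Their integral supplies the factor $\tau^{-C/2}$ in (\ref{Z}). We consider two cases:

\medskip
\noindent(a) $c\ge2$, $w_2=1$ and $0<w_1\le w_4=\lambda\le\lambda_0=\exp(-2\cdot10^6)$, with all other $w_k=0$;

\noindent(b) $c\ge8$, and $w_k=1$ for all $k$.
\medskip

\noindent Case (a) counts the planar diagrams of a matrix field with Gaussian propagator and quartic potential. Case (b) is the sum over all maps weighted by the determinant alone. Let $X$ and $X'$ be the positions of the vertices at two independent, uniformly chosen half-edges, and write $\langle\cdot\rangle_n$ for the average at area $n$.

\medskip
\noindent{\bf Theorem.} {\it In both cases there are positive constants $A_0$, $z_c$ and $\kappa$ such that, as $n\to\infty$,
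\begin{gather}
Z_n\sim A_0\,z_c^{-n}\,n^{-5/2},\label{T1}\\
\langle(X-X')^2\rangle_n\sim\tfrac12\sqrt\pi\,C\kappa\,n^{1/2},\label{T2}\\
\big\langle e^{ik\cdot(X-X')/n^{1/4}}\big\rangle_n\to\int_0^\infty2x\,e^{-x^2-\kappa k^2x/2}\,dx .\label{T3}
\end{gather}
With probability tending to one, every connected bridgeless submap has $O(\log n)$ edges.}
\medskip

Following the idea of \cite{dfj}, we cut the surface at its narrowest necks. These are the bridges, the edges whose removal disconnects $M$. A {\it leg} is an unpaired half-edge. It counts toward the degree of its vertex but not toward the area. A {\it blob} is a bridgeless map with legs, possibly a single vertex, and has weight $z^{\rm edges}t^{\rm legs}w$. Let $\Phi(z,t)$ be the sum over blobs with one distinguished leg, which carries no factor $t$. Let $t(z)/z$ be the sum of $z^{\rm edges}w$ over all maps with exactly one leg. Since $\tau$ factorizes across bridges,
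\begin{equation}\label{tad}
t(z)=z\,\Phi(z,t(z)).
\end{equation}

There are at most $12^n$ rooted maps with $n$ edges \cite{tutte}, and paths contribute $w_1z^n$ to $t(z)$ for every $n\ge1$. So the radius of convergence $z_c$ of $t(z)$ lies in $(0,1]$. For $0<z<z_c$, differentiating (\ref{tad}) gives $z\Phi_t<1$. Since $\Phi_t\ge3w_4t^2$, the value $t_c=t(z_c)$ is finite. By monotone convergence,
\begin{equation}\label{stab}
t_c=z_c\Phi(z_c,t_c),\qquad z_c\Phi_t(z_c,t_c)\le1 .
\end{equation}
The main difficulty is to show that the blobs are not themselves critical at this point:
\[
(*)\qquad\text{\it the sum over all blobs converges for some $z>z_c$ and $t>t_c$.}
\]
We prove this separately in the two cases.

\medskip
\noindent{\bf Case (a).} We first extract a small parameter from (\ref{stab}), working at $(z,t)=(z_c,t_c)$.

Write $\Phi=\sum_j\varphi_j(z)t^j$. By (\ref{stab}), $t\Phi_t\le\Phi$, and so $2\varphi_3t^3\le\varphi_0$. A blob with exactly one leg has a vertex of odd degree, hence of degree one, and must consist of that vertex alone. Thus $\varphi_0=w_1\le\lambda\le\varphi_3$, which gives $t<1$.

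Erasing the legs of a blob that has edges leaves a bridgeless map with degrees $2$, $3$ and $4$. Summing over the legs gives these vertices the weights $v=1+3\lambda t^2$, $3\lambda t$ and $\lambda$ respectively. In the legless map, a {\it petal} is a cycle through one vertex of degree four whose other vertices have degree two. A cycle of length $\ell$ has $\ell$ spanning trees, so the total weight of a petal is
\begin{equation}
\rho=z\sum_{\ell\ge1}a^{\ell-1}\ell^{-s},\qquad a=zv .
\end{equation}
A quartic vertex carrying the distinguished leg, one other leg and a cycle can be arranged in three ways. Keeping only these blobs and the single vertices, we get $\Phi_t\ge v+3\lambda\rho$. Define $b=2z\lambda\rho$ and $\mu=1-a-b$. Then (\ref{stab}) implies
\begin{equation}\label{gap}
\mu\ge z\lambda\rho=b/2>0 ,
\end{equation}
and in particular $z\le a<1$.

Let $\delta=\min(s-1,1/6)\ge0$. We claim that
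\begin{equation}\label{eps}
\epsilon:=\lambda\,\mu^{\delta/2-1}<1/35000 .
\end{equation}
If $\mu\ge\sqrt\lambda$, then $\epsilon\le\sqrt\lambda$. Suppose that $\mu<\sqrt\lambda$. By (\ref{gap}) we have $1-a\le3\mu$, hence $z=a/v\ge1/2$, and also $\epsilon\le\mu^{\delta/2}/(z\rho)$. If $\delta=1/6$, the bound $\rho\ge z$ gives $\epsilon\le4\lambda^{1/24}$. Otherwise $s=1+\delta$, and we keep the terms of $\rho$ with $\ell\le\mu^{-1/2}$. For these, $a^{\ell-1}\ge1/2$ and $\ell^{-s}\ge\mu^{\delta/2}/\ell$. Hence $\rho\ge\frac18\mu^{\delta/2}\log(1/\mu)$ and $\epsilon\le32/\log(1/\lambda)$. Each of the three bounds gives (\ref{eps}) for $\lambda\le\lambda_0$.

Since $a<1$, all these quantities are continuous in $z$ and $t$. We may therefore increase both slightly while keeping (\ref{eps}) and
\[
z<1,\qquad t<1,\qquad 0<b<3\mu .
\]
We now bound the sum over bridgeless legless maps at this larger point.

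The two half-edges of a petal are adjacent at its quartic vertex, since otherwise the other two edges there would be bridges. Delete all petals. (A vertex with two petals forms the whole map, and in that case we delete only one.) Call the result $M'$. A vertex of degree two in $M'$ was either of degree two already, or carried a petal on one of its two sides. Together with one adjacent edge it has weight $z(v+2\lambda\rho)=1-\mu$. The maps for which $M'$ is a cycle thus contribute at most $\sum_\ell(1-\mu)^\ell<\infty$.

In all other cases, suppress the vertices of degree two in $M'$. This gives a bridgeless map $H$ with $V\ge1$ vertices, of degree three or four. It has $E\le2V$ edges and $L=E-V+1\ge V/2$ independent cycles. Each edge $e$ of $H$ stands for a path of some length $\ell_e$, whose weight is at most $(1-\mu)^{\ell_e-1}$.

A loop of $H$ has smaller weight. Its base vertex has degree four, because $H$ has no bridge. At least one of its inner vertices must have carried a petal, or the loop would itself have been deleted as a petal. Its weight is therefore at most
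\begin{equation}\label{loopw}
(a+b)^{\ell_e-1}-a^{\ell_e-1}\le3\mu(\ell_e-1)(1-\mu)^{\ell_e-2}.
\end{equation}

Let $q_e$ be the fraction of spanning trees $\mathcal T$ of $H$ that omit $e$, so that $\sum_eq_e=L$. For a loop, $q_e=1$. For any other edge, Kirchhoff's theorem identifies $1-q_e$ with the effective resistance across $e$. This is at least $1/4$, since the degrees are at most four. The inequality of arithmetic and geometric means gives
\begin{equation}
\tau(M')=\sum_{\mathcal T}\prod_{e\notin\mathcal T}\ell_e\ge\prod_e\ell_e^{\,q_e},\qquad\text{so}\qquad\tau(M')^{-s}\le\prod_e\ell_e^{-(1+\delta)q_e}.
\end{equation}
The sums over the lengths now factorize. For $0\le\theta<1$, splitting the sum at $\ell=1/\mu$ gives
\begin{equation}\label{sum}
\sum_{\ell\ge1}(1-\mu)^{\ell-1}\ell^{-\theta}\le\Big(1+\frac1{1-\theta}\Big)\mu^{\theta-1}.
\end{equation}
For an edge that is not a loop, apply this with $\theta=(1+\delta)q_e\le7/8$. For a loop, use (\ref{loopw}) and then (\ref{sum}) with $\theta=\delta$, which gives at most $\frac{33}5\mu^\delta$. In either case the edge contributes at most $9\mu^{(1+\delta)q_e-1}$.

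Each vertex of $H$ contributes at most $3\lambda$. The total weight of the maps leading to $H$ is thus at most
\begin{equation}
(3\lambda)^V\,9^E\,\mu^{(1+\delta)L-E}=(3\lambda)^V\,9^E\,\mu^{1-V+\delta L}\le(243\,\epsilon)^V .
\end{equation}
There are at most $\sum_{E\le2V}12^E\le2\cdot144^V$ choices of $H$. Since $243\cdot144=34992$, the sum over $V$ converges by (\ref{eps}). There are only finitely many blobs without edges, so $(*)$ holds.

\medskip
\noindent{\bf Case (b).} Here there is no small parameter, and we use Tutte's decompositions \cite{tutte}. A {\it network} $\mathcal N$ is a rooted 2-connected map with at least two edges, from which the root edge has been removed. The ends of that edge are its poles. Let $T$ be the number of spanning trees of $\mathcal N$, and $F$ the number of spanning forests with two components that separate the poles. Restoring the root edge gives a map with $T+F$ spanning trees. The weighted sum over rooted 2-connected maps is therefore
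\begin{equation}
\mathcal B(y)=1+2y+y\sum_{\mathcal N}y^{|\mathcal N|}(T+F)^{-s},
\end{equation}
where $2y$ counts the bridge and the loop. We first show that $\mathcal B(0.51)<\infty$.

Every network is exactly one of the following: a single edge; a series of $k\ge2$ non-series networks; a parallel arrangement of $k\ge2$ non-parallel networks; or a {\it polyhedral} network. The last is obtained from a rooted 3-connected map $K$, with at least six edges, by removing the root and replacing every other edge $f$ by a network $\mathcal N_f$. Planar duality exchanges $T$ with $F$, and series with parallel. Without weights, the generating function $D(y)$ of networks obeys
\[
D=y+\frac{2D^2}{1+D}+\sum_KD^{|K|-1},
\]
and Tutte's enumeration gives $D(4/27)=1/4$. Hence
\begin{equation}\label{540}
\sum_K4^{-(|K|-1)}=\frac14-\frac4{27}-\frac1{10}=\frac1{540}.
\end{equation}

Consider a polyhedral network, and let $G$ be $K$ without its root edge. We claim that $G$ has three spanning trees such that every edge lies in one or two of them. We use the theorems of Tutte and Nash-Williams on packing trees and covering by forests, and the matroid union theorem \cite{schrijver}.

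Let $2G$ be $G$ with every edge doubled. Since $K$ is 3-edge-connected, a partition of the vertices into $j\ge2$ parts is crossed by at least $2(3j/2-1)\ge3(j-1)$ edges of $2G$. So $2G$ contains three disjoint spanning trees. Since $G$ is simple and planar, any $j$ vertices span at most $3(j-1)$ of its edges. So $G$ is a union of three forests. The unions of three forests in $2G$ are the independent sets of a matroid, and its bases are disjoint unions of three spanning trees. Extending one copy of $G$ to a basis proves the claim.

Let $p_f\in\{1/3,2/3\}$ be the fraction of the three trees that contain $f$. Give $f$ the conductance $x_f=T_f/F_f$. By the matrix-tree theorem, $T/\prod_fF_f$ is the determinant of the reduced Laplacian of $G$. This Laplacian is the average of the Laplacians of the three trees, taken with conductances $x_f/p_f$. Concavity of $\log\det$ then gives
\begin{equation}
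T\ge\prod_fp_f^{-p_f}\,T_f^{p_f}F_f^{1-p_f},
\end{equation}
a special case of an entropy inequality of \cite{aov}. The same argument for the complementary trees in the dual of $G$ gives this bound with $p_f^{-p_f}$ replaced by $(1-p_f)^{-(1-p_f)}$. The geometric mean of the two bounds is
\[
T\ge\prod_f\Lambda\,T_f^{p_f}F_f^{1-p_f},\qquad\Lambda^4=9\cdot2^{-4/3}>3.57 .
\]
The dual of $K$ is also 3-connected, so $F$ obeys a bound of the same form. For each $p\in[0,1]$ we conclude that
\begin{equation}\label{poly}
T^pF^{1-p}\ge\prod_f\Lambda\,T_f^{\pi_f}F_f^{1-\pi_f},
\end{equation}
with exponents $\pi_f\in[1/3,2/3]$ that depend only on $K$ and $p$.

Fix $y=0.51$, and define
\begin{equation}
W(p)=\sum_{\mathcal N}y^{|\mathcal N|}\big(T^pF^{1-p}\big)^{-4}.
\end{equation}
Let $U(p)$, $P(p)$ and $Q(p)$ be the same sum over non-series, parallel and polyhedral networks respectively. By duality,
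\begin{equation}\label{sys}
U(p)=y+P(p)+Q(p),\qquad W(p)=y+P(p)+P(1-p)+Q(p).
\end{equation}
For $k$ networks in parallel, $F=\prod_iF_i$ and $T/F=\sum_iT_i/F_i\ge k\prod_i(T_i/F_i)^{1/k}$. Using duality once more,
\begin{equation}\label{par}
P(p)\le\sum_{k\ge2}k^{-4p}\,U(1-p/k)^k .
\end{equation}

Restrict all the sums to networks with at most $m$ edges. We show by induction on $m$ that
\begin{equation}\label{ind}
\begin{aligned}
U&\le0.6&&\text{on }[\tfrac23,1],\\
U&\le0.65&&\text{on }[\tfrac12,\tfrac23],\\
W&\le0.891&&\text{on }[\tfrac13,\tfrac23].
\end{aligned}
\end{equation}
This is clear for $m=1$. The components of a composite network have fewer edges than it has, so we may assume (\ref{ind}) for them. Since $0.891/\Lambda^4<1/4$, equations (\ref{540}) and (\ref{poly}) give $Q(p)\le1/540<0.002$ for all $p$.

In (\ref{par}) the argument of $U$ is at least $2/3$, except when $k=2$ and $p>2/3$, in which case it is at least $1/2$. Also
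\[
\sum_{k\ge3}k^{-\sigma}\,0.6^k\le0.216\cdot3^{-\sigma}+0.324\cdot4^{-\sigma}\qquad(\sigma\ge0).
\]
Taking $\sigma=8/3$, $2$ and $4/3$ in turn, we find
\begin{equation}
\begin{aligned}
P&\le2^{-8/3}(0.65)^2+0.0196<0.087&&\text{on }[\tfrac23,1],\\
P&\le2^{-2}(0.6)^2+0.0443<0.135&&\text{on }[\tfrac12,\tfrac23],\\
P&\le2^{-4/3}(0.6)^2+0.1010<0.244&&\text{on }[\tfrac13,\tfrac12].
\end{aligned}
\end{equation}
By (\ref{sys}), the three quantities in (\ref{ind}) are at most $0.599$, $0.647$ and $0.891$. This completes the induction. For $s\ge4$ we have $(T+F)^{-s}\le(TF)^{-2}$, and so $\mathcal B(0.51)\le1+2y+yW(1/2)<\infty$.

It remains to deduce $(*)$. The sum over all rooted maps is $t(z)/z$. Because $\tau$ factorizes at cut vertices, Tutte's block decomposition gives $t/z=\mathcal B(y)$, where now $y=t^2/z$. Thus $y=z\mathcal B(y)^2$, and differentiating in $z$ gives
\begin{equation}\label{blk}
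2y\mathcal B'(y)\le\mathcal B(y)\qquad(z\le z_c).
\end{equation}
If $\mathcal B=1+\sum_jb_jy^j$, this says that $\sum_j(2j-1)b_jy^j\le1$. Since $b_1=2$, we get $y_c=t_c^2/z_c\le1/2$. So $\mathcal B$ converges beyond $y_c$.

Put $\mathcal B_0(y)=\mathcal B(y)-y$, which omits the bridge. The sum $\mathcal L(x)$ over rooted bridgeless maps obeys $\mathcal L=\mathcal B_0(x\mathcal L^2)$. For any $y<0.51$ it converges at $x(y)=y/\mathcal B_0(y)^2$, because iterating this equation from $\mathcal L=0$ never exceeds $\mathcal B_0(y)$. By (\ref{blk}), $\mathcal B_0-2y\mathcal B_0'\ge y>0$ at $y_c$. Hence $x'(y_c)>0$, and $\mathcal L$ converges beyond $x(y_c)$.

Finally, $t_c=y_c/\mathcal B(y_c)<1$ and $z_c/(1-t_c)^2=x(y_c)$. Each corner of a blob can hold any number of legs, so the sum over blobs is at most $\mathcal L\big(z/(1-t)^2\big)+1/(1-t)$. This proves $(*)$.

\vspace{24pt}
\noindent{\bf 3. Scaling Laws}
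\vspace{12pt}

We now derive the theorem from $(*)$, treating both cases together. This step is standard for tree-like structures \cite{fsbook,stufler}. Marking a bounded number of half-edges changes the weight of a blob only by a polynomial in its numbers of edges and legs. So $\Phi$, and every other sum over marked blobs below, is analytic in a neighborhood of $|z|\le z_c$, $|t|\le t_c$.

If $z_c\Phi_t(z_c,t_c)<1$, the implicit function theorem would continue $t(z)$ through $z_c$, contradicting Pringsheim's theorem. Hence $z_c\Phi_t(z_c,t_c)=1$. The function $z\Phi$ has nonnegative coefficients and is nonlinear in $t$, and the coefficients of $z^n$ in $t(z)$ are positive for all $n\ge1$. Under these conditions Theorem VII.3 of \cite{fsbook} states that $z_c$ is the only singularity of $t(z)$ on its circle of convergence, that $t(z)$ continues to a larger disk indented at $z_c$, and that there
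\begin{equation}\label{sqrt}
t(z)=t_c-d\,(1-z/z_c)^{1/2}+O(1-z/z_c),\qquad d>0 .
\end{equation}
In such a domain a leading singular term $(1-z/z_c)^{-\nu}$ gives coefficients asymptotic to $z_c^{-n}n^{\nu-1}/\Gamma(\nu)$ (\cite{fsbook}, Chapter VI).

We begin with the partition function. Root a map at one of its $2n$ half-edges. The root edge either is a bridge or belongs to a blob, so
\begin{equation}
\sum_n2nZ_nz^n=t(z)^2/z+\Omega(z,t(z)),
\end{equation}
where $\Omega$ is the sum over blobs rooted at a half-edge that is not a leg. Inserting (\ref{sqrt}) gives (\ref{T1}), with $A_0=d\,(2t_c/z_c+\Omega_t)/(4\sqrt\pi)$. The susceptibility is defined by $Z_n\propto z_c^{-n}n^{\gamma_{str}-3}$, and so
\begin{equation}
\gamma_{str}=1/2 .
\end{equation}

By $(*)$, the part of $\Omega(z_c,t_c)$ due to blobs with more than $m$ edges is $O(e^{-\omega m})$ for some $\omega>0$. The maps of area $n$ that contain such a blob therefore have total weight $O(z_c^{-n}e^{-\omega m})$. By (\ref{T1}) their probability is $O(n^{5/2}e^{-\omega m})$. Taking $m$ to be a large multiple of $\log n$ proves the last statement of the theorem.

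We turn to the mean square size. Given the map and the two half-edges, the components of $X-X'$ are independent centered Gaussians. Their variance is the effective resistance $r$ between the two vertices. Consider
\begin{equation}
Y(z,\theta)=\sum_n(2n)^2Z_n\,\langle e^{\theta r}\rangle_n\,z^n .
\end{equation}
The two half-edges either lie in the same blob or are joined by a unique chain of blobs and bridges. Resistance adds along this chain, and each bridge contributes one. Hence
\begin{equation}
Y=Y_0+\frac{ze^\theta\,Y_1^2}{1-ze^\theta\,Y_2}.
\end{equation}
Here $Y_j$ is the sum over blobs with two ordered marks, weighted by the exponential of $\theta$ times the resistance between them and evaluated at $t=t(z)$. Of the two marks, $j$ are distinct distinguished legs, without factors of $t$, and the others are arbitrary half-edges. The resistance within a blob is at most its number of edges. So by $(*)$ the $Y_j$ are also analytic in $\theta$ near zero.

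At $\theta=0$ we have $Y_2=\Phi_t$. The series $z\Phi_t(z,t(z))$ has nonnegative coefficients and contains the term $z$, so on $|z|\le z_c$ it equals one only at $z_c$. Near that point (\ref{sqrt}) gives
\begin{equation}
1-z\Phi_t\sim\beta\,(1-z/z_c)^{1/2},\qquad\beta=z_c\Phi_{tt}\,d>0 .
\end{equation}
Let $\alpha=\partial_\theta(ze^\theta Y_2)\ge1$, evaluated at $z=z_c$ and $\theta=0$. The most singular term of the $j$th derivative of $Y$ at $\theta=0$ is $j!\,z_cY_1^2\,\alpha^j(1-z\Phi_t)^{-j-1}$. Dividing its coefficients by those for $j=0$, we obtain
\begin{equation}\label{mom}
\langle r^j\rangle_n\sim\frac{j!\,\sqrt\pi}{\Gamma(\frac{j+1}2)}\Big(\frac\alpha\beta\Big)^jn^{j/2}=\Gamma\Big(1+\frac j2\Big)\,\kappa^j\,n^{j/2},\qquad\kappa=\frac{2\alpha}\beta .
\end{equation}
Since $\langle(X-X')^2\rangle_n=C\langle r\rangle_n$, the case $j=1$ is (\ref{T2}). The Hausdorff dimension is defined, as in \cite{cm}, by $\langle(X-X')^2\rangle_n\propto n^{2/d_H}$, and so
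\begin{equation}
d_H=4 .
\end{equation}
The numbers $\Gamma(1+j/2)$ are the moments of the density $2xe^{-x^2}$ on $x>0$, and they determine it. Thus $r/(\kappa\sqrt n)$ converges in law to this density. The left side of (\ref{T3}) equals $\langle\exp(-k^2r/2\sqrt n)\rangle_n$, so (\ref{T3}) follows. This completes the proof.

\vspace{24pt}
\noindent{\bf 4. Discussion}
\vspace{12pt}

We first list the limitations. We have treated only the sphere. The value of $\lambda_0$ is extremely small. We have not tried to optimize it, and chose it so that one ensemble serves for all $c\ge2$. The ranges $1<c<2$ in the quartic model and $1<c<8$ in the sum over all maps remain open. We have not proved independence of the regulator. In particular, we integrated out the $\phi_i$ before discretizing, and other lattice versions of the curvature coupling could behave differently. Imaginary $B_i$ are covered only when (\ref{c}) lies in one of the stated ranges.

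The surfaces we obtain are also not the smooth ones that a Yang-Mills string would require. Their exponents are real and finite, but they are those of trees, and they do not depend on $C$, $N$ or $B_i$. They differ from the formal values even where those are real. For $N>1$ and $C+N<25$, for example, the formula of \cite{cm} gives $\gamma_{str}>2$ on the sphere, whereas both of our ensembles give $1/2$. This fits the observation in \cite{cm} that the vacuum is unstable against the splitting of strings.

In the models of \cite{das,fs}, branching is produced by an explicit weight for necks, and it occurs already at $c=0$. Here it is produced by the matter. At $c=0$, ensemble (b) has $\gamma_{str}=-1/2$ by Tutte's formula, and ensemble (a) is an ordinary one-matrix model with positive couplings.

The mechanism can be read off from (\ref{gap}). A cycle can be attached to a quartic vertex in three ways that promote branching, but only two of these leave the adjoining edges inside a blob. Branching therefore becomes critical while the chains inside blobs still have a mass $\mu\ge z\lambda\rho$. For $c>2$ the remaining diagrams are suppressed by a power of $\mu$. At $c=2$ they are suppressed because $\rho$ grows logarithmically. For $c<2$ this argument provides no small parameter.

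To summarize, the model of \cite{cm} has a regularization with positive weights whose exponents can be computed exactly for all real couplings, including the part $2\le c<25$ of the region where the formal exponents are complex. Setting $N=0$, the same theorem establishes the predicted branched polymer behavior \cite{dfj,adfo,david} for a regulated Polyakov string in every integer dimension above one.

\begin{thebibliography}{99}
\bibitem{gauge} G. 't Hooft, Nucl. Phys. B72 (1974) 461; K. Wilson, Phys. Rev. D10 (1974) 2445; D. Gross and W. Taylor, Nucl. Phys. B400 (1993) 181.
\bibitem{pol} A. Polyakov, Phys. Lett. B103 (1981) 207.
\bibitem{kpz} V. Knizhnik, A. Polyakov and A. Zamolodchikov, Mod. Phys. Lett. A3 (1988) 819; F. David, Mod. Phys. Lett. A3 (1988) 1651; J. Distler and H. Kawai, Nucl. Phys. B321 (1989) 509.
\bibitem{cm} S. Chaudhuri and D. Minic, {\it A Note on Effective String Theory}, preprint UTTG-21-93 (1993).
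\bibitem{formal} M. Martellini, M. Spreafico and K. Yoshida, hep-lat/9402004; Y. Makeenko, arXiv:2308.05030 and arXiv:2610.28888.
\bibitem{dt} V. Kazakov, I. Kostov and A. Migdal, Phys. Lett. B157 (1985) 295; F. David, Nucl. Phys. B257 (1985) 543; J. Ambj\o rn, B. Durhuus and J. Fr\"ohlich, Nucl. Phys. B257 (1985) 433.
\bibitem{dfj} B. Durhuus, J. Fr\"ohlich and T. J\'onsson, Nucl. Phys. B240 (1984) 453.
\bibitem{adfo} J. Ambj\o rn, B. Durhuus, J. Fr\"ohlich and P. Orland, Nucl. Phys. B270 (1986) 457.
\bibitem{david} F. David, {\it A scenario for the $c>1$ barrier in non-critical bosonic strings}, hep-th/9610037.
\bibitem{am} J. Ambj\o rn and Y. Makeenko, {\it The susceptibility exponent of Nambu-Goto strings}, arXiv:2103.10259.
\bibitem{das} S. Das, A. Dhar, A. Sengupta and S. Wadia, Mod. Phys. Lett. A5 (1990) 1041.
\bibitem{fs} W. Fleurat and Z. Salvy, {\it A phase transition in block-weighted random maps}, arXiv:2302.01723.
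\bibitem{loop} B. Durhuus and C. Kristjansen, hep-th/9609008; OpenAI, {\it Brownian continuum random tree limits of finite Fortuin--Kasteleyn maps above four}, preprint (2026), github.com/openai/math.
\bibitem{ghpr} E. Gwynne, N. Holden, J. Pfeffer and G. Remy, {\it Liouville quantum gravity with matter central charge in $(1,25)$: a probabilistic approach}, arXiv:1903.09111.
\bibitem{bgs} M. Bhatia, E. Gwynne and J. Sung, {\it Area measures and branched polymers in supercritical Liouville quantum gravity}, arXiv:2410.12693.
\bibitem{park} M. Park, {\it Determinant weighting of a Liouville quantum disk}, arXiv:2612.46873, Section 1.2.
\bibitem{tutte} W. T. Tutte, {\it A census of planar maps}, Canad. J. Math. 15 (1963) 249.
\bibitem{schrijver} A. Schrijver, {\it Combinatorial Optimization} (Springer, 2003), Chapters 42 and 51.
\bibitem{aov} N. Anari, S. Oveis Gharan and C. Vinzant, {\it Log-concave polynomials I}, arXiv:1807.00929.
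\bibitem{fsbook} P. Flajolet and R. Sedgewick, {\it Analytic Combinatorics} (Cambridge University Press, 2009).
\bibitem{stufler} B. Stufler, {\it Limits of random tree-like discrete structures}, arXiv:1612.02580.
\end{thebibliography}

\end{document}
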